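\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{\mathbf{Var}}}
\newcommand{\one}{\mathbf{1}}

\title{A stretched-exponential bound in Majority Dynamics on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider asynchronous majority dynamics on $\Z^d$, also known as zero-temperature Glauber dynamics. The vertices start with independent colours, equal to $+1$ with probability $p$. At the rings of its own Poisson clock, each vertex takes the colour that prevails among its neighbours.

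A folklore conjecture asserts that, for $d\geq2$ and $p>1/2$, every vertex eventually keeps colour $+1$. Morris (2011) proved this for fixed $p$ and large $d$, by a method that needs $p-1/2\gg d^{-1/2}$. We prove it for $p\geq 1/2+\exp(-d^{\alpha})$, for every $\alpha<1/6$ and all large $d$. The conjecture itself remains open.

The proof develops Jaffe's two-day analysis of majority dynamics on random graphs into an analysis of polynomially many days on the lattice.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about local interactions is whether they can turn a slight global preference into complete agreement. It arises for opinions in a population, and also for a ferromagnet that is suddenly cooled from a very high temperature. The following process is a standard model for both.

\begin{definition}
(Asynchronous Majority Dynamics). Each $v\in\Z^d$ has a colour $X_t(v)\in\{-1,+1\}$ at each time $t\geq0$. The initial colours are independent, with $\PP(X_0(v)=+1)=p$. The vertices carry independent Poisson clocks of rate $1$. When its clock rings, a vertex takes the colour held by more than half of its $2d$ neighbours. If there is no such colour, it tosses a fair coin.
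\end{definition}

We say that colour $+1$ \textit{wins} if, almost surely, each vertex has colour $+1$ from some time onwards. Let $p_c(\Z^d)$ be the infimum of the values of $p$ for which this happens. Symmetry and monotonicity give $p_c(\Z^d)\geq1/2$, and a folklore conjecture states that equality holds for all $d\geq2$. See \cite{Morris}, and see \cite{GS} for a recent discussion.

Fontes, Schonmann and Sidoravicius \cite{FSS} proved that $p_c(\Z^d)<1$ for $d\geq2$. Morris \cite{Morris} then proved that $p_c(\Z^d)\to1/2$ as $d\to\infty$. His argument uses the fact that almost every vertex sees a majority of $+1$ from the start, so it needs $p-1/2\gg d^{-1/2}$. To our knowledge, no smaller advantage has been shown to suffice. In this paper, we reach an advantage that is smaller than every power of $1/d$.

More is known for graphs with few short cycles. On the $k$-regular tree, the threshold exceeds $1/2$ when $k=3$ \cite{Howard}, and it tends to $1/2$ as $k\to\infty$ \cite{CM}. For synchronous updates, Kanoria and Montanari \cite{KM} showed that it does so faster than any power of $1/k$, using the independence of the branches of a tree. For random regular graphs at positive temperature, see \cite{GSS,LS}.

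Our starting point is the work on synchronous dynamics on $G(n,p)$, for which we refer to \cite{BCOTT,TV,Jaffe,GoelSah}. Jaffe \cite{Jaffe} followed a small advantage through two days rather than one. To do so, he freezes a vertex and studies the response of the remaining vertices (his set $\hat R_v$), and he isolates the vertices that are on the edge of a tie (his set $S^*_{uv}$). We use both devices. We cut time into short days, show that a frozen vertex is tied for a fair part of many of them, and deduce that each such day multiplies the advantage by a constant.

\section{Main Result}

\begin{theorem}\label{main}
For every $\alpha\in(0,1/6)$ there is a constant $d_0$ such that, if $d\geq d_0$ and $p\geq\frac12+\exp(-d^\alpha)$, then colour $+1$ wins on $\Z^d$. In particular,
\[
\frac12\leq p_c(\Z^d)\leq\frac12+\exp(-d^{\alpha}).
\]
\end{theorem}

This falls short of the conjectured equality, which we do not prove in any dimension. It narrows the range of $p$ left open from an interval of polynomially small length to one of stretched-exponentially small length.

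\section{Relations with unanimity on finite graphs}

The same advantage produces unanimity on large tori.

\begin{theorem}
Let $\alpha,d,p$ be as in Theorem \ref{main}, and run the process on $(\Z/L\Z)^d$. With probability tending to $1$ as $L\to\infty$, all vertices have colour $+1$ by time $\sqrt L$.
\end{theorem}
\begin{proof}
We use Theorem \ref{boxes} below, and its notation. Choose $i$ with $5R_i\leq L<5R_{i+1}$. By monotonicity, each vertex has colour $-1$ at time $s_i\leq\sqrt L$ with probability at most $\epsilon_i$. Moreover, $L^d\epsilon_i\leq5^dR_i^{-6d^2}\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Write $\Lambda_R=[-R,R]^d\cap\Z^d$. Let $X^{(R)}$ be the process in which all vertices outside $\Lambda_R$ are frozen at $-1$. Under the natural coupling, $X^{(R)}\leq X$. Set
\[
R_0=4d^8,\qquad R_{i+1}=R_i^{6d},\qquad s_i=\sqrt{R_i},
\]
\[
\epsilon_i=\PP\big(X^{(2R_i)}_{s_i}(v)=-1\text{ for some }v\in\Lambda_{R_i}\big).
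\]
The rest of the paper is devoted to the following statement about finite boxes.

\begin{theorem}\label{boxes}
Under the assumptions of Theorem \ref{main}, $\epsilon_i\leq R_i^{-12d^2}$ for every $i\geq0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{boxes}]
At time $s_i$, all of $\Lambda_{R_{i+1}+1}$ has colour $+1$, except with probability at most $(3R_{i+1})^d\epsilon_i\leq3^dR_i^{-6d^2}$. Compare $X$ with the constant $+1$ process, using Lemma \ref{speed}. The origin then keeps colour $+1$ throughout $[s_i,s_{i+1}]$, except with a further probability of at most $3^de^{-R_{i+1}}$. Both bounds are summable in $i$, so the Borel--Cantelli lemma and translation invariance give the result.
\end{proof}

\section{Overview of the proof}

We use the following notation. Some standard auxiliary facts are proved in Appendix \ref{app}.

\begin{itemize}
\item $\theta:=2p-1$ is the initial advantage, and $m_t:=\E X_t(0)$.
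\item $Af(v):=\sum_{z\sim v}f(z)$ and $Q:=A/(2d)$. The \textit{margin} at $v$ is the even integer $H_t(v):=AX_t(v)$. The vertex $v$ is \textit{tied} if its margin is $0$.
\item We fix $a\in(\alpha,1/6)$ and put
\[
t_0:=d^{a-1/2},\qquad n:=\lceil d^{2a}\rceil .
\]
Thus $nt_0=\mathcal O(d^{3a-1/2})$ tends to $0$ polynomially fast.
\item $c$ and $C$ denote positive absolute constants that may change from line to line. We always take $d$ large in terms of $\alpha$ and $a$. All estimates are uniform in $\theta$.
\end{itemize}

\begin{definition}
Give each ring an independent uniform mark $U\in[0,1]$. A \textit{rule} is a family of nondecreasing functions $g_t:\mathbb R\to[0,1]$, piecewise continuous in $t$. Under this rule, a vertex with margin $x$ that rings at time $t$ takes colour $+1$ if $U\leq g_t(x)$, and colour $-1$ otherwise. Put
\[
\gamma_t:=\sup_{x\in2\Z}\big(g_t(x+2)-g_t(x)\big),\qquad\Gamma_T:=\int_0^T\gamma_t\,\mathrm dt .
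\]
Majority dynamics has the rule $g(x)=(1+\operatorname{sgn}x)/2$, for which $\gamma_t=1/2$.
\end{definition}

All processes are driven by the same marked rings. Two of them therefore stay ordered if their initial colourings, rules and frozen vertices are ordered. We refer to this as \textit{monotonicity}.

We prove Theorem \ref{boxes} in six steps.
\begin{enumerate}
\item We show that $A$ acts on centred local observables as if its norm were $\mathcal O(\sqrt{dn})$.
\item We show that, while $m_t\leq10/\sqrt d$, a frozen vertex spends a fraction of order $d^{-1/2}$ of its time tied.
\item We join ties on different days into chains. This shows that $m_t$ exceeds $10/\sqrt d$ by time $t_0$.
\item We show that, by time $13n$, colour $-1$ is very rare around a given vertex, with a failure probability that is doubly exponentially small in $n$.
\item We deduce the bound on $\epsilon_0$.
\item We pass from $\epsilon_i$ to $\epsilon_{i+1}$.
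\end{enumerate}

In \cite{Jaffe}, the edges at the frozen vertex supply fresh randomness. A lattice has no random edges, and Step 1 takes their place. The improvement over \cite{Morris} comes from Steps 1--4. In Step 5 we confine the minority to a set that is closed under bootstrap percolation, as is done in \cite{BBM,Morris}. Step 6 is a version of the multiscale argument of \cite{FSS}, which we give in full because we need to know how it depends on $d$.

\section{Step 1 - Sums over a neighbourhood}

In this section, $X$ follows an arbitrary rule from i.i.d.\ initial colours. The first lemma uses the well-known combination of coupling and martingales (compare \cite{CCR}).

\begin{lemma}\label{conc}
Let $F$ be a function of finitely many of the paths $(X_t(y))_{t\leq T}$. Suppose that altering the path at $y$ changes $F$ by at most $\xi(y)$. Let $\sigma>0$ satisfy $\sigma^2\geq(1+T)\|e^{\Gamma_TA}\xi\|_2^2$. Then
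\[
\Var F\leq\sigma^2\qquad\text{and}\qquad\PP(F-\E F\geq x)\leq e^{1-x/\sigma}.
\]
\end{lemma}
\begin{proof}
It suffices to work in a finite box with a frozen exterior, and then let the box grow. Consider two copies of the process that differ at time $u$ only at $z$. Let $\pi_t(y)$ be the probability that they differ at $y$ at some time in $[u,t]$. A difference appears at $y$ at a rate of at most $\gamma_t$ times the number of neighbours at which the copies differ. Hence
\[
\pi_t\leq\delta_z+\int_u^t\gamma_sA\pi_s\,\mathrm ds,
\]
and iteration gives $\pi_T\leq e^{\Gamma_TA}\delta_z$. The expected effect on $F$ is therefore at most $b(z)$, where $b:=e^{\Gamma_TA}\xi$. This bound holds whatever the history before time $u$.

Reveal the initial colours one at a time, and then reveal the rings in chronological order. In the Doob martingale of $F$, the increment due to $X_0(z)$ lies in an interval of length $b(z)$. The rest of the martingale is the compensated sum, over the rings, of the conditional expected effect of inserting that ring; this is the martingale representation for Poisson processes \cite{LP}. A ring at $z$ has an effect of absolute value at most $b(z)$.

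It follows that $\Var F\leq(\frac14+T)\|b\|_2^2$. Also $b(z)\leq\sigma$, and $e^y-1-y\leq y^2$ for $|y|\leq1$. Hoeffding's lemma and the exponential martingale then give
\[
\E e^{(F-\E F)/\sigma}\leq\exp\big((\tfrac18+T)\|b\|_2^2/\sigma^2\big)\leq e.
\]
Markov's inequality finishes the proof.
\end{proof}

To evaluate $\sigma$, we will use the bound
\begin{equation}\label{heat}
\|e^{\Gamma A}A^j\delta_0\|_2^2\leq(4dj)^je^{8d\Gamma^2}\qquad(j\geq1).
\end{equation}
By Parseval's identity, the left side is $\E[W^{2j}e^{2\Gamma W}]$, where $W=2\sum_{i=1}^d\cos\Theta_i$ and the $\Theta_i$ are independent uniform angles. The moment $\E W^{4j}$ counts closed walks of length $4j$. The steps of such a walk can be matched in opposite pairs, so $\E W^{4j}\leq(4j-1)!!\,(2d)^{2j}\leq(4dj)^{2j}$. Further, $\E e^{2x\cos\Theta_1}=\sum_{l}x^{2l}/l!^2\leq e^{x^2}$, so $\E e^{4\Gamma W}\leq e^{16d\Gamma^2}$. The Cauchy--Schwarz inequality gives \eqref{heat}.

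\begin{definition}
An \textit{observable} of radius $r$ and horizon $T$ is a family $f=(f(v))_{v\in\Z^d}$ of the following form. The variable $f(0)$ is a $[-1,1]$-valued measurable function of the paths $(X_t(y))_{t\leq T}$ with $\|y\|_1\leq r$, and $f(v)$ is its translate by $v$. We omit the argument when it is $0$.
\end{definition}

On a regular tree, the spectral measure of a centred factor of i.i.d.\ variables is supported on the spectrum of the tree \cite{BV}. The next lemma is an approximate substitute on $\Z^d$.

\begin{lemma}\label{spectral}
Let $f$ have radius $r$ and horizon $T$. Let $j$ be an integer such that $4(1+T)(2d+1)^{2r}e^{8d\Gamma_T^2}\leq e^j$. Then
\[
\Var(Af)\leq30dj\,\big(\Var f+e^{-j}\big).
\]
\end{lemma}
\begin{proof}
Since $f$ is stationary, there is a measure $\nu$ on $[-2d,2d]$ with $\int x^{2l}\,\mathrm d\nu=\Var(A^lf)$ for all $l\geq0$. Apply Lemma \ref{conc} to $F=A^jf(0)$. We may take $\xi$ to be a sum of at most $(2d+1)^r$ translates of $2A^j\delta_0$. By \eqref{heat} and the assumption on $j$, we obtain $\int x^{2j}\,\mathrm d\nu\leq(4edj)^j$. With $\lambda^2=4e^2dj\leq30dj$, it follows that
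\[
\int x^2\,\mathrm d\nu\leq\lambda^2\nu(\mathbb R)+\lambda^{2-2j}\int x^{2j}\,\mathrm d\nu\leq\lambda^2\big(\Var f+e^{-j}\big).\qedhere
\]
\end{proof}

\begin{corollary}\label{gap}
If $T\leq13n$, $\Gamma_T\leq t_0$ and $r\leq d^a$, then
\[
\Var(Af)\leq300dn\,\big(\Var f+e^{-10n}\big).
\]
\end{corollary}
\begin{proof}
We have $8d\Gamma_T^2\leq8n$ and $4(1+T)(2d+1)^{2r}=e^{o(n)}$, so we may take $j=10n$.
\end{proof}

\section{Step 2 - Ties at a frozen vertex}

We return to the majority rule. Call $\theta\in[0,1]$ \textit{undecided} if $m_t\leq10/\sqrt d$ for all $t\leq t_0$. By symmetry and monotonicity, $m_t\geq0$, and if $\theta$ is undecided then so is every $\theta'\in[0,\theta]$.

Throughout this section, $\theta$ is undecided. Write $H_t=H_t(0)$ and $e_t=\E H_t-\E H_0$, so that $|e_t|\leq20\sqrt d$. As $\theta=m_0\leq10/\sqrt d$, the local limit theorem for the binomial distribution gives
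\begin{equation}\label{llt}
\max_x\PP(H_0=x)\leq\frac C{\sqrt d},\qquad\PP(H_0=x)\geq\frac c{\sqrt d}\quad\text{for even }|x|\leq30\sqrt d .
\end{equation}
The rates at which a vertex $z$ changes to $+1$ and to $-1$ are
\[
\varphi^+_t(z)=\one_{X_t(z)=-1}\,g(H_t(z)),\qquad\varphi^-_t(z)=\one_{X_t(z)=1}\,\big(1-g(H_t(z))\big).
\]
Thus $H_t$ jumps by $\pm2$ at rate $r_t^\pm:=A\varphi_t^\pm(0)$. Let $\rho^\pm_t:=\E r_t^\pm$, and let $V$ be the supremum of $\Var r_t^\pm$ over both signs and all $t\leq t_0$. We first show that these rates are almost deterministic.

\begin{lemma}\label{rates}
We have $t_0V/d=o(\sqrt{t_0}/\log d)$, and $\rho_t^\pm\geq cd$ for all $t\leq t_0$.
\end{lemma}
\begin{proof}
Define $\tilde\varphi_t^\pm(z)$ in the same way as $\varphi^\pm_t(z)$, with $X_0(z)$ in place of $X_t(z)$ and $H_0(z)+e_t$ in place of $H_t(z)$. Since $e_t=2\int_0^t(\rho_u^+-\rho_u^-)\,\mathrm du$, we have
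\[
H_t-H_0-e_t=M_t+2\int_0^t\big[(r^+_u-\rho_u^+)-(r_u^--\rho_u^-)\big]\,\mathrm du .
\]
Here $M$ is a compensated sum of jumps of size $\pm2$, which occur at total rate at most $2d$. Hence $\E e^{\zeta M_t}\leq e^{8dt\zeta^2}$ for $|\zeta|\leq1/2$.

Put $w=2\sqrt{dt_0}\log d$. Taking $\zeta=\pm(dt_0)^{-1/2}$ gives $\PP(|M_t|\geq w/2)\leq C/d$. The integral term has second moment at most $16t_0^2V$, so its absolute value reaches $w/2$ with probability at most $Ct_0V/d$. If neither event occurs, the origin has not rung, and $|H_0+e_t|\geq w$, then $\varphi_t^\pm=\tilde\varphi_t^\pm$. By \eqref{llt},
\begin{equation}\label{mismatch}
\PP(\varphi_t^\pm\neq\tilde\varphi_t^\pm)\leq C\big(\sqrt{t_0}\log d+t_0V/d\big).
\end{equation}

The observable $\tilde\varphi_t^\pm$ has radius $1$ and horizon $0$. Lemma \ref{spectral} with $j=\lceil3\log d\rceil$ gives $\Var(A\tilde\varphi_t^\pm)\leq Cd\log d$. Applying Corollary \ref{gap} and \eqref{mismatch} to $\varphi_t^\pm-\tilde\varphi_t^\pm$, we find
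\[
V\leq Cd\,(1+n\sqrt{t_0})\log d+Cnt_0V.
\]
Since $nt_0\to0$, the last term can be absorbed into the left side. Hence
\[
t_0V/d\leq C\sqrt{t_0}\,(\sqrt{t_0}+nt_0)\log d,
\]
which proves the first claim.

The right side of \eqref{mismatch} is now $o(1)$. Since $X_0(0)$ and $H_0$ are independent, \eqref{llt} gives $\E\tilde\varphi_t^\pm\geq c$. This proves the second claim.
\end{proof}

An upper bound on the chance of a tie follows from Erd\H os's antichain argument \cite{Erdos}.

\begin{lemma}\label{sperner}
There is an absolute constant $C_1$ such that $\PP(H_t=0)\leq C_1/\sqrt d$ for $t\leq t_0$.
\end{lemma}
\begin{proof}
Let $S$ be the set of neighbours of $0$ that do not ring by time $t_0$. By Chebyshev's inequality, $|S|\geq d$ with probability $1-\mathcal O(1/d)$. Condition on all marked rings and on the initial colours outside $S$. By monotonicity, $H_t$ is then strictly increasing in each initial colour in $S$, so $\{H_t=0\}$ is an antichain. By the LYM inequality, its probability is at most $\max_l\PP(\mathrm{Bin}(|S|,p)=l)\leq C/\sqrt{|S|}$.
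\end{proof}

Let $\kappa\geq1$ be an absolute constant, to be chosen shortly, and set
\[
\tau=\kappa/\sqrt d,\qquad N=\lfloor t_0/\tau\rfloor,\qquad\beta=\sqrt{\tau/d}\,\log d .
\]
The \textit{days} are the $N$ intervals $((i-1)\tau,i\tau]$ with $1\leq i\leq N$. For an interval $I$, let $O_I(v)$ be the amount of time in $I$ for which $v$ is tied. For a day $I$, define
\[
\ell_I(v):=\min\{O_I(v),\beta\}\cdot\one\{X_t(v)=-1\text{ for all }t\leq t_0\}.
\]

\begin{lemma}\label{days}
The constant $\kappa$ can be chosen so that $\E\ell_I\geq40/d$ for at least $cd^a$ days $I$.
\end{lemma}
\begin{proof}
Let $\beta'=\sqrt{t_0/d}\,\log d$, and consider the following function of the path $(H_t)_{t\leq t_0}$:
\[
\Phi:=\min\Big\{\beta',\sum_{I\text{ a day}}\min\{O_I,\beta\}\Big\}.
\]
We first evaluate it on a simpler path. Let $\hat H_t=H_0+S_t$, where $S$ is independent of $H_0$, starts at $0$, and jumps by $\pm2$ at the times of independent Poisson processes with intensities $\rho_t^\pm$. We put a hat on each quantity computed from $\hat H$.

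The variable $S_t$ has mean $e_t$ and variance at most $8dt_0=o(d)$. By \eqref{llt}, we therefore have $\PP(\hat H_t=0)\geq c/\sqrt d$. A Poisson variable with mean $x$ has no atom larger than $C/\sqrt x$, so Lemma \ref{rates} gives $\PP(S_t=S_u)\leq C/\sqrt{d(t-u)}$ for $u<t$. Integrating these bounds, we see that every interval $J\subseteq[0,t_0]$ satisfies
\[
\E\hat O_J\geq c|J|/\sqrt d,\qquad\E\hat O_J^2\leq C\sqrt{|J|/d}\;\E\hat O_J .
\]
Take $J=(0,N\tau]$. Using $\min\{x,y\}\geq x-x^2/y$ twice, we obtain
\begin{equation}\label{reference}
\E\hat\Phi\geq\E\hat O_J-\frac{\E\hat O_J^2}{\beta'}-\sum_I\frac{\E\hat O_I^2}{\beta}\geq\Big(1-\frac C{\log d}\Big)\E\hat O_J\geq\frac{ct_0}{\sqrt d}.
\end{equation}

We now freeze the origin. Let $\mathcal E$ be the event that $X_0(0)=-1$ and that the origin does not ring by time $t_0$, so $\PP(\mathcal E)\geq1/3$. Conditioning on $\mathcal E$ affects neither the law of $H_0$ nor the other clocks. Hence $H$ still jumps at the rates $r^\pm_t$, and $\E[(r_t^\pm-\rho_t^\pm)^2\mid\mathcal E]\leq3V$. By Lemmas \ref{entropy} and \ref{rates},
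\[
\Big(\sqrt{\E[\Phi\mid\mathcal E]}-\sqrt{\E\hat\Phi}\Big)^2\leq C\beta'\,t_0V/d=o(t_0/\sqrt d).
\]
Together with \eqref{reference}, this gives
\[
\sum_I\E\ell_I\geq\tfrac13\E[\Phi\mid\mathcal E]\geq c_1N\tau/\sqrt d=c_1N\kappa/d,
\]
where $c_1>0$ does not depend on $\kappa$.

By Lemma \ref{sperner}, each term of the sum is at most $C_1\kappa/d$. Consequently, at least $c_1N/(2C_1)$ of the terms are at least $c_1\kappa/(2d)$. We take $\kappa=\max\{1,80/c_1\}$.
\end{proof}

\section{Step 3 - Chains of ties}

This section contains the amplification of the advantage.

\begin{proposition}\label{amplify}
If $\theta\geq\exp(-d^\alpha)$, then $m_{t_1}>10/\sqrt d$ for some $t_1\leq t_0$.
\end{proposition}

For the next two lemmas, suppose that $\theta$ is undecided. List the days given by Lemma \ref{days} in increasing order as $I_1,\dots,I_k$, so that $cd^a\leq k\leq d^a$. We retain only those ties that are preceded by enough ties at neighbouring vertices, by setting
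\[
Z_1:=\ell_{I_1},\qquad Z_{i+1}(v):=\ell_{I_{i+1}}(v)\,\one\{AZ_i(v)\geq20\}.
\]

\begin{lemma}\label{retain}
$\E Z_i\geq20/d$ for all $i\leq k$.
\end{lemma}
\begin{proof}
This is clear for $i=1$. Suppose that it holds for $i$. The observable $Z_i/\beta$ has radius $i$ and horizon $t_0$, so Corollary \ref{gap} gives
\[
\Var(AZ_i)\leq300dn\,\big(\beta\,\E Z_i+\beta^2e^{-10n}\big)\leq600dn\beta\,\E Z_i .
\]
The mean of $AZ_i$ is $2d\,\E Z_i\geq40$. By Chebyshev's inequality,
\[
\PP(AZ_i<20)\leq\frac{\Var(AZ_i)}{(d\,\E Z_i)^2}\leq30n\beta .
\]
Hence $\E Z_{i+1}\geq40/d-30n\beta^2$, and $n\beta^2=\mathcal O(d^{2a-3/2}\log^2d)=o(1/d)$.
\end{proof}

Call a vertex $z$ \textit{pivotal} if reversing $X_0(z)$, and changing nothing else, reverses $X_{t_0}(0)$.

\begin{lemma}\label{pivotal}
The expected number of pivotal vertices is at least $6^k/(2d)$.
\end{lemma}
\begin{proof}
A \textit{chain} is a walk $v_1,\dots,v_k=0$ whose $k-1$ steps use distinct coordinates. In particular, $\|v_i\|_1=k-i$. We call the chain \textit{open} if:
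\begin{itemize}
\item each $v_i$ has colour $-1$ throughout $[0,t_0]$;
\item $v_1$ does not ring in $[0,t_0]$;
\item for $i\geq2$, the vertex $v_i$ rings exactly once in $[0,t_0]$, at a time in $I_i$ when it is tied.
\end{itemize}

The first vertex of an open chain is pivotal. Indeed, change $X_0(v_1)$ to $+1$. The new process dominates $X$, and in it $v_1$ has colour $+1$ up to time $t_0$. Thus $v_2$ has a positive margin when it rings, takes colour $+1$, and keeps it. The same then happens to $v_3,\dots,v_k$ in turn.

Let $\mathcal X$ be the $\sigma$-field generated by all colours during $[0,t_0]$. By Lemma \ref{silent}, the conditions at different vertices are independent given $\mathcal X$. Let $q_i(v)$ be the conditional probability that $v$ satisfies the conditions imposed on $v_i$. If $v$ has colour $-1$ throughout, then its rings have conditional intensity $1-g(H_t(v))$. This is at most $1$, and it equals $1/2$ at ties. Therefore
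\[
q_i(v)\geq\tfrac12e^{-t_0}\ell_{I_i}(v)\geq\tfrac13Z_i(v)\quad\text{for all }i,\qquad q_i(v)\leq\tau\quad\text{for }i\geq2 .
\]

Let $N_z$ be the number of open chains with $v_1=z$. To bound its first moment, we build chains backwards from $v_k=0$. Suppose that $v_k,\dots,v_i$ have been chosen, with $i\geq2$ and $Z_i(v_i)>0$. At most $2k$ neighbours of $v_i$ are excluded as choices for $v_{i-1}$. The sum of $Z_{i-1}$ over the other neighbours is at least $20-2k\beta\geq18$. By Lemma \ref{retain},
\begin{equation}\label{first}
\sum_z\E N_z\geq3^{-k}\,18^{k-1}\,\E Z_k\geq6^k/d .
\end{equation}

For the second moment, fix a chain $(v_i)$ from $z$. Another chain $(v_i')$ from $z$ can meet it only at equal indices. Given $\mathcal X$ and given that the first chain is open, the second is open with probability
\[
\prod_{i:\,v_i'\neq v_i}q_i(v_i')\leq\tau^{|\{i:\,v_i'\neq v_i\}|}.
\]
Each $v_i'$ is one of at most $k$ neighbours of $v'_{i-1}$ that are closer to $0$. The sum of these probabilities is therefore at most $(1+k\tau)^k$, which is at most $2$ because $k^2\tau\to0$.

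Thus $\E[N_z^2\mid\mathcal X]\leq2\,\E[N_z\mid\mathcal X]$, and the Cauchy--Schwarz inequality gives $\PP(N_z\geq1)\geq\E N_z/2$. We now sum over $z$ and use \eqref{first}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{amplify}]
Suppose that $\theta$ is undecided. Given the marked rings, $X_{t_0}(0)$ is almost surely an increasing function of finitely many initial colours. Russo's formula \cite{Russo} and Fubini's theorem give
\[
m_{t_0}=\int_0^\theta\sum_z\PP_{\theta'}(z\text{ is pivotal})\,\mathrm d\theta',
\]
where $\PP_{\theta'}$ refers to the initial advantage $\theta'$. Every $\theta'\in[0,\theta]$ is undecided, so Lemma \ref{pivotal} gives $1\geq\theta\,6^{cd^a}/(2d)$. As $a>\alpha$, this forces $\theta<\exp(-d^\alpha)$.
\end{proof}

\section{Step 4 - Making the minority rare}

From now on, $\theta\geq\exp(-d^\alpha)$. Fix a time $t_1$ as in Proposition \ref{amplify}, and let
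\[
T:=t_1+2+10n\leq13n,\qquad B:=\{v:X_T(v)=-1\}.
\]
For the majority rule, Corollary \ref{gap} applies only up to time $2t_0$. To go further, we use a rule that is less favourable to colour $+1$, but has a much smaller value of $\gamma_t$.

\begin{lemma}\label{rare}
For every vertex $v$, we have $\PP\big(Q^n\one_B(v)\geq16^{-n}\big)\leq\exp(-e^n)$.
\end{lemma}
\begin{proof}
Let $Y$ agree with $X$ up to time $t_1$. Afterwards, let it follow the rule
\[
g_t(x)=\min\Big\{1,\frac{\max\{x,0\}}{d\mu_t}\Big\},\qquad\text{where}\quad\mu_t=\min\Big\{\frac{10}{\sqrt d}+\frac{t-t_1}4,\ \frac12\Big\}.
\]
Since $g_t\leq g$, we have $Y\leq X$. For this process,
\[
\Gamma_T\leq\frac{t_0}2+\int_{t_1}^T\frac{2\,\mathrm dt}{d\mu_t}\leq\frac{t_0}2+\frac{C(n+\log d)}d\leq t_0 ,
\]
so Corollary \ref{gap} applies to $Y$ up to time $T$. Write $y_t=\E Y_t(0)$. For $t>t_1$,
\begin{equation}\label{ode}
y_t'=2\,\E g_t(AY_t)-1-y_t\geq1-y_t-2\,\PP(AY_t<d\mu_t).
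\end{equation}

We first claim that $y_t\geq\mu_t$ on $[t_1,t_1+2]$. The observable $(Y_t-Y_0)/2$ has variance at most $t$, and $\Var(AY_0)\leq2d$. Hence
\[
\Var(AY_t)\leq4d+Cdn\,(t+e^{-10n}).
\]
On this interval, $t\leq t_0+4\mu_t$ and $\mu_t\geq10/\sqrt d$. Whenever $y_t\geq\mu_t$, Chebyshev's inequality therefore gives
\[
\PP(AY_t<d\mu_t)\leq\frac{\Var(AY_t)}{(d\mu_t)^2}\leq\frac4{100}+C\Big(nt_0+\frac n{\sqrt d}+ne^{-10n}\Big)\leq\frac1{16}.
\]
We have $y_{t_1}>\mu_{t_1}$. At a first time with $y_t=\mu_t$, inequality \eqref{ode} would give $y_t'\geq3/8$. This is impossible, since $\mu$ has slope at most $1/4$. The claim follows.

Now let $t\geq t_1+2$, so that $\mu_t=1/2$, and put $u_t=\PP(Y_t(0)=-1)$. By the claim, $u_{t_1+2}\leq1/4$. Whenever $u_t\leq1/4$, we have $\E AY_t\geq d$, and Corollary \ref{gap} gives
\[
\PP(AY_t<d/2)\leq\frac{Cn}d\,(u_t+e^{-10n})\leq\frac{u_t}2+e^{-10n}.
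\]
By \eqref{ode}, we then have $u_t'\leq-u_t/2+e^{-10n}$. So $u_t$ never exceeds $1/4$, and
\[
u_T\leq e^{-5n}+2e^{-10n}\leq2e^{-5n}.
\]

Finally, let $F=Q^n\one_{\{Y_T=-1\}}(v)$. This is at least $Q^n\one_B(v)$, and its mean is $u_T$. We apply Lemma \ref{conc} with $\xi=Q^n\delta_v$. By \eqref{heat},
\[
(1+T)\|e^{\Gamma_TA}\xi\|_2^2\leq(1+T)(n/d)^ne^{8n}\leq e^{-10n}.
\]
Taking $\sigma=e^{-5n}$, we conclude that
\[
\PP(F\geq16^{-n})\leq\exp\big(3-(e^5/16)^n\big)\leq\exp(-e^n).\qedhere
\]
\end{proof}

\section{Step 5 - Clearing the first box}

\begin{lemma}\label{base}
$\epsilon_0\leq R_0^{-12d^2}$.
\end{lemma}
\begin{proof}
Recall that $s_0=2d^4$. Divide $[T,s_0]$ into $n$ intervals, each of length at least $d^3$. Suppose that
\begin{itemize}
\item[(i)] $Q^n\one_B<16^{-n}$ throughout $\Lambda_{3R_0}$, and
\item[(ii)] every vertex of $\Lambda_{3R_0}$ rings in each of the $n$ intervals.
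\end{itemize}
Let $B'=B\cap\Lambda_{2R_0}$. By (i), we have $Q^l\one_{B'}<16^{-n}$ on all of $\Z^d$, for every $l\geq n$. Let $X'$ be majority dynamics started at time $T$ with colour $-1$ exactly on $B'$. We will show that $X'_{s_0}\equiv+1$.

Define
\[
\psi=\sum_{i=0}^{n-1}(4Q)^i\one_{B'},\qquad D_0=\{\psi\geq1\},\qquad D_{i+1}=\{v\in D_i:Q\one_{D_i}(v)\geq\tfrac12\}.
\]
Then $B'\subseteq D_0\subseteq\Lambda_{3R_0}$, and
\[
4Q\psi\leq\psi+(4Q)^n\one_{B'}<\psi+1.
\]
For $v\notin D_0$, it follows that $Q\one_{D_0}(v)\leq Q\psi(v)<1/2$. So fewer than half of the neighbours of such a vertex lie in $D_0$, and in $X'$ colour $-1$ never leaves $D_0$.

Suppose that colour $-1$ is confined to $D_i$ from the start of interval $i+1$ onwards. Each vertex of $D_i\setminus D_{i+1}$ then has a positive margin at all these times. By (ii), it takes colour $+1$ permanently during that interval. By induction, colour $-1$ is confined to $D_n$ at time $s_0$. But $D_n$ is empty, because
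\[
\one_{D_n}\leq(2Q)^n\psi\leq2^n\sum_{i=0}^{n-1}4^i\,16^{-n}<1 .
\]

By two applications of Lemma \ref{speed}, the colourings $X^{(2R_0)}_{s_0}$, $X_{s_0}$ and $X'_{s_0}$ agree on $\Lambda_{R_0}$, except with probability at most $2(3R_0)^de^{-R_0}$. Lemma \ref{rare} bounds the probability that (i) fails. Altogether,
\[
\epsilon_0\leq(7R_0)^d\big(\exp(-e^n)+ne^{-d^3}+2e^{-R_0}\big)\leq R_0^{-12d^2}.\qedhere
\]
\end{proof}

\section{Step 6 - Larger boxes, and the proof of Theorem \ref{boxes}}

We argue by induction on $i$, starting from Lemma \ref{base}. Write $R=R_i$ and $R'=R_{i+1}=R^{6d}$, and assume that $\epsilon_i\leq R^{-12d^2}$.

Consider the points $x\in R\Z^d$ with $x+\Lambda_{2R}\subseteq\Lambda_{2R'}$. There are at most $R^{6d^2}$ of them, and the boxes $x+\Lambda_R$ cover $\Lambda_{3R'/2}$. Call $x$ \textit{bad} if the translate by $x$ of the event defining $\epsilon_i$ occurs. By monotonicity, if $x$ is not bad, then $X^{(2R')}_{s_i}\equiv+1$ on $x+\Lambda_R$.

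Points at pairwise $\ell^\infty$-distance greater than $4R$ are bad independently. The probability that there are $13d$ such bad points is therefore at most
\[
\big(R^{6d^2}\epsilon_i\big)^{13d}\leq R^{-78d^3}.
\]
If there are not, then the vertices of $\Lambda_{3R'/2}$ with colour $-1$ in $X^{(2R')}_{s_i}$ are covered by at most $13d$ cubes of side $11R$. As long as two boxes of this cover are within graph distance $2$, replace them by the smallest box containing both. This ends with at most $13d$ boxes, at mutual distance at least $3$, whose sides are at most $156dR\leq R^{3/2}$.

Start majority dynamics on $\Z^d$ at time $s_i$, with colour $-1$ exactly on these boxes. A vertex outside the boxes has at most one neighbour in their union, so it keeps colour $+1$. Since $(R^{3/2})^{d+1}\leq R^{2d}$ and $s_{i+1}-s_i\geq2R^{2d+1}$, Lemma \ref{erosion} shows that all the boxes have colour $+1$ at time $s_{i+1}$, except with conditional probability at most $13d\,2^{-R}$.

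By monotonicity, the same is true for the process that starts from $X^{(2R')}_{s_i}$ on $\Lambda_{3R'/2}$ and from $+1$ elsewhere. By Lemma \ref{speed}, this process agrees with $X^{(2R')}$ on $\Lambda_{R'}$ at time $s_{i+1}$, except with probability at most $(3R')^de^{-R'/2}$. Since $R\geq4d^8$, we obtain
\[
\epsilon_{i+1}\leq R^{-78d^3}+13d\,2^{-R}+(3R')^de^{-R'/2}\leq R^{-72d^3}=R_{i+1}^{-12d^2}.
\]
This proves Theorem \ref{boxes}, and with it Theorem \ref{main}. \qed

\section{Concluding Remarks}

The exponent $1/6$ comes from the requirement $nt_0\to0$. The size of $n$ is in turn dictated by Lemma \ref{conc}, which treats every vertex as if it were tied. In reality, a vertex has only about $\sqrt d$ tied neighbours. Heuristically, the advantage then grows at a rate of order $\sqrt d$ for a time of order $1$, so we expect that a sharper form of Step 1 would allow every $\alpha<1/2$.

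The full conjecture seems to need a different idea. When $d$ is fixed and $p$ is very close to $1/2$, large domains of both colours should form before the advantage becomes visible. One would then have to follow the advantage through the motion of their boundaries.

\appendix
\section{Some Standard Facts}\label{app}

\begin{lemma}\label{speed}
Let $R,h$ be positive integers, and consider a time interval of length $t\leq h/(15d)$. Suppose that two processes agree on $\Lambda_{R+h}$ at its start, and that both follow the majority rule in $\Lambda_{R+h}$. Then they agree on $\Lambda_R$ throughout the interval, outside an event of probability at most $(2R+1)^de^{-h}$.
\end{lemma}
\begin{proof}
Trace a disagreement in $\Lambda_R$ backwards in time. This produces a walk on $h$ vertices, ending in $\Lambda_R$, along which clocks ring in chronological order. The expected number of such sequences of rings is at most $(2R+1)^d(2dt)^h/h!$, and $(2dt)^h/h!\leq(2e/15)^h\leq e^{-h}$.
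\end{proof}

\begin{lemma}\label{silent}
Condition on all colours during $[0,t_0]$. The marked rings that do not change a colour then form a Poisson process of unit intensity on the set $\mathcal S$ of all triples $(v,t,U)$ at which a ring would have no effect.
\end{lemma}
\begin{proof}
Insert finitely many marked rings into a realisation. They all have no effect in the new realisation if and only if they all lie in the set $\mathcal S$ of the old one, and in that case no colour path is altered. By the multivariate Mecke formula \cite{LP}, the conditional factorial moment measures of the rings without effect are therefore products of Lebesgue measure on $\mathcal S$. These moment measures determine the Poisson law.
\end{proof}

\begin{lemma}\label{entropy}
Let $(H_t)_{t\leq T}$ jump by $\pm2$ at bounded rates $r_t^\pm$, with respect to some filtration. Let $\hat H$ have the same initial law, and let it jump by $\pm2$ at the times of independent Poisson processes, whose intensities $\rho_t^\pm$ are bounded away from $0$ and $\infty$. For every function $\Phi$ of the path with $0\leq\Phi\leq b$,
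\[
\Big(\sqrt{\E\Phi(H)}-\sqrt{\E\Phi(\hat H)}\Big)^2\leq b\sum_\pm\int_0^T\frac{\E(r_t^\pm-\rho_t^\pm)^2}{\rho_t^\pm}\,\mathrm dt .
\]
\end{lemma}
\begin{proof}
Let $f$ be the density of the law of $H$ with respect to that of $\hat H$. By the triangle inequality in $L^2$, the left side is at most $b\,\E(f(\hat H)^{1/2}-1)^2$. The last expectation is at most the relative entropy $\E\log f(H)$.

The jump rates $\tilde r_t^\pm$ of $H$ in its own filtration are conditional expectations of $r_t^\pm$. The likelihood formula for point processes \cite[Chapters II and VI]{Bremaud} gives
\[
\E\log f(H)=\sum_\pm\int_0^T\E\Big[\tilde r_t^\pm\log\frac{\tilde r_t^\pm}{\rho_t^\pm}-\tilde r_t^\pm+\rho_t^\pm\Big]\,\mathrm dt .
\]
It remains to apply the bound $x\log(x/y)-x+y\leq(x-y)^2/y$ and Jensen's inequality.
\end{proof}

The last lemma is a crude form of the layer-by-layer erosion bound of \cite{FSS}.

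\begin{lemma}\label{erosion}
Run majority dynamics, from any colouring, in a box of $\Z^d$ with at most $l$ vertices on each side and with its exterior frozen at $+1$. For every positive integer $k$, the probability that colour $-1$ is still present at time $2kl^{d+1}$ is at most $2^{-k}$.
\end{lemma}
\begin{proof}
Let $E_j$ be the largest expected time for colour $-1$ to disappear from such a box in $\Z^j$. By Markov's inequality and the Markov property, it suffices to show that $E_d\leq l^{d+1}$. By monotonicity, we may start with colour $-1$ on the whole box.

For $j=1$, colour $-1$ always occupies an interval. While its length $x\leq l$ is positive, $x$ decreases by one at rate $1$, and it increases by one at rate at most $1$. Thus $\sum_{i=1}^x(l+1-i)$ has drift at most $-1$, and $E_1\leq l^2$.

For $j\geq2$, each vertex in the top layer of the box has a neighbour of colour $+1$ above it. Its margin is therefore at least its margin within the layer. So the layer dominates the $(j-1)$-dimensional process, and it takes colour $+1$ permanently in expected time at most $E_{j-1}$. Removing the layers in turn gives $E_j\leq lE_{j-1}$.
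\end{proof}

\end{document}
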